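\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Two Wiener processes suffice]
{On the number of Wiener processes needed for strong solvability of It\^o equations with measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $dx_t=b(t,x_t)\,dt+\sigma\,dw_t$ in $\bR^d$ with a constant $d\times k$ matrix $\sigma$ and a drift that is only square integrable. If $\dv b$ is bounded below and $k=2$, then, however large $d$ is, for almost every $\sigma$ the equation has a pathwise unique strong solution in the class of processes with bounded densities. For $k\geq3$, solutions in this class are strong and unique with no condition on $\dv b$. For $k=1$ half a derivative of $b$ is sufficient, and this cannot be lowered if $d\geq3$.
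\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the It\^o equation
\begin{equation}\label{sde}
x_t=x_0+\int_0^t b(s,x_s)\,ds+\sigma w_t,\qquad t\in[0,T],
\end{equation}
in $\bR^d$, where $w_t$ is a $k$-dimensional Wiener process, $\sigma$ is a constant $d\times k$ matrix, and $b$ has no smoothness.

It has been known since Zvonkin \cite{Zv} and Veretennikov \cite{Ve} that nondegenerate noise makes equations with measurable drift strongly solvable. Much of the later work asks how singular the drift may be, see \cite{KR,BFGM,RZ,KM}. N.V. Krylov \cite{Kr} estimated the derivatives of solutions with respect to the initial data when $b$ and the gradient of the diffusion coefficient are small in a parabolic Morrey class. D. Luo and G. Zhao \cite{LZ} constructed flows of homeomorphisms under small form bounds. In all these papers the noise acts in all $d$ directions. We ask how much noise is really needed.

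For degenerate $\sigma$ there are two kinds of results. Those of the first kind extend the theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{Am} and deal with solutions having bounded densities, see \cite{Fi,LL,Zh,CJ18}. They allow any $\sigma$, but require essentially a full derivative of $b$, or at least of its part outside the range of $\sigma$. Those of the second kind assume that the drift carries the noise to the remaining directions through a H\"ormander structure, see \cite{CdR,WZ,CHM}. They allow any starting point, and require a H\"older exponent of at least $2/3$ in the noiseless variables. For a \emph{prescribed} $\sigma$ of small rank some such smoothness is unavoidable, since $b$ can be built out of the variables that the noise does not move.

We show that this obstruction is exceptional. Let $b$ be any square integrable drift with divergence bounded below. Then a Wiener process in \emph{almost any two-dimensional plane} makes \eqref{sde} strongly well posed in the sense of the DiPerna--Lions theory. The number two does not depend on $d$, and for $d\geq3$ it cannot be replaced by one. We know of no earlier uniqueness theorem with $k<d$ in which all components of $b$ are merely measurable in all variables.

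Our starting point is the method of \cite{BFGM,Kr}. There one writes a parabolic equation in a doubled number of variables, takes the derivative off $b$ by integrating by parts, and absorbs the result using ellipticity (and, in \cite{Kr}, the Adams theorem). We can afford to integrate by parts only along the columns of $\sigma$. Three observations make this enough.

First, if $k\geq3$, then, for almost every $\sigma$, a given $L_2$-function is a sum of an $H^1$-function and derivatives of $H^1$-functions along the columns of $\sigma$. For $k=2$ this fails only by a logarithm. The computation is the one behind Kaufman's proof of Marstrand's projection theorem \cite{Ka} and behind velocity averaging \cite{GLPS}. Averaging along straight lines was used for Newton's equation with rough force by Champagnat and Jabin \cite{CJ10}.

Second, bounded solutions of the degenerate Fokker--Planck equation automatically have square integrable derivatives along the noise. Here we decompose the energy flux as in \cite{CCFS} and average it over scales. For such averaging in transport equations see \cite{BJ,DPF}.

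Third, in place of the moments of the derivative used in \cite{Kr}, we estimate an entropy of the joint distribution of two solutions. Its dissipation is exactly what the integration by parts along the noise costs. The entropy controls the logarithmic functional of Crippa and De Lellis \cite{CDL}, and, as in \cite{BC}, a bound of order $o(\ln(1/\eps))$ for that functional suffices. A relation between Fisher information and the separation of trajectories of smooth equations appears in \cite{BBP}.

We finish with notation. We fix $T\in(0,\infty)$ and set $Q=(0,T)\times\bR^d$, $B_r=\{|x|<r\}$, $D_j=\partial/\partial x^j$, $Du=(D_ju)$,
$$
Z_i=\sigma^{ji}D_j\quad(i=1,\dots,k),\qquad Zu=(Z_iu),\qquad \Delta_\sigma=Z_iZ_i .
$$
Repeated coordinate indices are summed, starting from $1$. The norm in $L_p(\bR^d)$ is $\|\cdot\|_p$, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the scalar product in $L_2(\bR^d)$. By $\hat f$ we denote the unitary Fourier transform in $x$, by $H^s$ the $L_2$-based Sobolev spaces, and by $|\Gamma|$ the Lebesgue measure of $\Gamma$. We fix an even nonnegative $\zeta\in C_0^\infty(B_1)$ with unit integral and set $\zeta_\delta=\delta^{-d}\zeta(\cdot/\delta)$ and $f^{(\delta)}=f*\zeta_\delta$, the convolution being in $x$. The letter $N$ stands for finite constants that may change from line to line.

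\section{Main results and discussion}

Throughout, $b$ is a Borel $\bR^d$-valued function of class $L_2(Q)$. In a solution of \eqref{sde}, $w_t$ is a Wiener process relative to a complete filtration $\{\cF_t\}$, and $x_t$ is continuous and $\cF_t$-adapted. We call a solution \emph{regular} if there is a constant $K$ such that
$$
P(x_t\in\Gamma)\leq K|\Gamma|\quad\text{for all $t\in[0,T]$ and Borel $\Gamma\subset\bR^d$}.
$$
For $\delta>0$ let $x^\delta_t$ be the unique solution of
\begin{equation}\label{sded}
x^\delta_t=x_0+\int_0^t b^{(\delta)}(s,x^\delta_s)\,ds+\sigma w_t .
\end{equation}
We say that \eqref{sde} has \emph{property} (U) if

(a) any two regular solutions with the same initial distribution have the same distribution in $C([0,T],\bR^d)$, and

(b) for any regular solution, $\sup_{t\leq T}|x^\delta_t-x_t|\to0$ in probability as $\delta\downarrow0$.

By (b), every regular solution is then \emph{strong}, that is, adapted to the completed filtration generated by $x_0$ and $w$. Also by (b), two regular solutions with the same $x_0$ and $w$ coincide.

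For existence we use the standard assumption that, for a nonnegative $\lambda\in L_1(0,T)$ and almost all $t$,
\begin{equation}\label{div}
\dv b(t,\cdot)\geq-\lambda(t)\quad\text{in the sense of distributions}.
\end{equation}
Here is our main result. ``Almost every $\sigma$'' refers to Lebesgue measure on $\bR^{d\times k}$.

\begin{theorem}\label{t.two}
Let $k\geq2$, and let $b\in L_2(Q)$ satisfy \eqref{div}. Then, for almost every $\sigma$, equation \eqref{sde} has property {\rm(U)}, and for any $w$ and any $\cF_0$-measurable $x_0$ with bounded density it has a regular strong solution.
\end{theorem}

With one more Wiener process the uniqueness part needs no assumption on the divergence.

\begin{theorem}\label{t.three}
Let $b\in L_2((0,T),H^s)$, where
$$
s=0\ \text{ if }k\geq3,\qquad s>0\ \text{ if }k=2,\qquad s=1/2\ \text{ if }k=1 .
$$
Then, for almost every $\sigma$, equation \eqref{sde} has property {\rm(U)}. If in addition \eqref{div} holds, the existence assertion of Theorem \ref{t.two} holds too.
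\end{theorem}

The next theorem shows that one Wiener process is not enough in Theorem \ref{t.two} and that the exponent $1/2$ is sharp.

\begin{theorem}\label{t.one}
Let $d\geq3$, $k=1$, $T=1$. There is a bounded, compactly supported, divergence free $b$ such that $\sup_t\|b(t,\cdot)\|_{C^\alpha}<\infty$ for all $\alpha<1/2$ and, for almost every $\sigma\in\bR^d$, on some probability space equation \eqref{sde} has two different regular solutions with the same $x_0$ and $w$.
\end{theorem}

Theorems \ref{t.two} and \ref{t.three} come from an explicit condition on the pair $(b,\sigma)$. For $\eps\geq0$ set (with $1/0=\infty$)
$$
\cE_\eps=\int_0^T\!\!\int_{\bR^d}\frac{\min(|\xi|,1/\eps)^2}{1+|\sigma^*\xi|^2}\,|\hat b(t,\xi)|^2\,d\xi dt,
$$
and consider two assumptions:

\smallskip
(A) $\cE_0<\infty$;

(B) $\cE_\eps=o(\ln(1/\eps))$ as $\eps\downarrow0$, and \eqref{div} holds.
\smallskip

\noindent Observe that (A) and \eqref{div} together imply (B).

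\begin{theorem}\label{t.crit}
Under either {\rm(A)} or {\rm(B)}, equation \eqref{sde} has property {\rm(U)}. Under {\rm(B)}, it has a regular strong solution for any $w$ and any $\cF_0$-measurable $x_0$ with bounded density.
\end{theorem}

The analytic part of the proof concerns the equation
\begin{equation}\label{fp}
\partial_tu=(1/2)\Delta_\sigma u-\dv(bu).
\end{equation}
By a \emph{bounded solution} of \eqref{fp} we mean a Borel function $u=u_t(x)$, of any sign, such that $\sup_t(\|u_t\|_1+\|u_t\|_\infty)<\infty$ and
$$
(u_t,\phi)=(u_0,\phi)+\int_0^t\big(u_s,(1/2)\Delta_\sigma\phi+b\cdot D\phi\big)\,ds
$$
for all $t\in[0,T]$ and $\phi\in C_0^\infty(\bR^d)$.

\begin{theorem}\label{t.fp}
Under either {\rm(A)} or {\rm(B)}, every bounded solution of \eqref{fp} satisfies $Zu\in L_2(Q)$ and is uniquely determined by $u_0$.
\end{theorem}

\begin{remark}
Conditions (A) and (B) depend on $\sigma$ only through its range. Hence the noise in Theorem \ref{t.two} may be arbitrarily small. For $\sigma=0$ condition (A) is the DiPerna--Lions condition $b\in L_2((0,T),H^1)$. For $\sigma$ of rank $d$ it reduces to $b\in L_2(Q)$, the usual setting of the energy method for \eqref{fp}, see \cite{LL}. Our point is the range $0<k<d$.
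\end{remark}

\begin{remark}
By taking $x_0$ with a positive density and conditioning on it, one gets from Theorem \ref{t.two} strong solutions for almost every nonrandom starting point. In contrast with \cite{Kr,LZ}, we say nothing about all starting points, continuity of the flow, or variable $\sigma$, and we do not address the conjecture stated in \cite{Kr}. On the other hand, we need neither ellipticity nor smallness, and $L_2(Q)$ is supercritical for the parabolic scaling. We do not know whether regular solutions exist for almost all $\sigma$ when $3\leq k<d$ and $b$ is bounded but does not satisfy \eqref{div}.
\end{remark}

\begin{remark}
The exceptional set of $\sigma$ depends on $b$ and cannot be removed, and $L_2(Q)$ cannot be replaced by $L_q(Q)$ with $q<2$. See Remarks \ref{r.exc} and \ref{r.q}.
\end{remark}

\section{Averaging over the directions of the noise}

The following lemma reduces Theorems \ref{t.two} and \ref{t.three} to Theorem \ref{t.crit}.

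\begin{lemma}\label{l.proj}
(i) Under the assumptions of Theorem \ref{t.three}, $\cE_0<\infty$ for almost every $\sigma$.

(ii) If $k\geq2$ and $b\in L_2(Q)$, then $\cE_\eps=o(\ln(1/\eps))$ for almost every $\sigma$.
\end{lemma}

Proof. Let the entries of $\sigma$ be independent standard normal variables. Then $\sigma^*\xi$ is distributed as $Rg$, where $R=|\xi|$ and $g$ is standard normal in $\bR^k$. In polar coordinates one sees that
$$
E\frac{R^2}{1+R^2|g|^2}\leq
\begin{cases}
N,&k\geq3,\\
N\ln(2+R),&k=2,\\
NR,&k=1.
\end{cases}
$$
In case (i) this gives $E\cE_0<\infty$. In case (ii) it shows that, almost surely,
$$
\int_0^T\!\!\int_{\bR^d}\frac{|\xi|^2}{\ln(2+|\xi|)}\,\frac{|\hat b|^2}{1+|\sigma^*\xi|^2}\,d\xi dt<\infty .
$$
Since $R^2/\ln(2+R)$ is increasing,
$$
\frac{\min(R,1/\eps)^2}{\ln(2+1/\eps)}\leq\frac{R^2}{\ln(2+R)}.
$$
The left-hand side tends to zero as $\eps\downarrow0$, and dominated convergence yields (ii). \qed

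\begin{remark}
For $k\geq3$ the Borel set $\{\sigma:\cE_0=\infty\}$ has Hausdorff dimension at most $dk-(k-2)$. Otherwise, by Frostman's lemma, it carries a compactly supported probability measure $\mu$ which gives mass at most $Nr^{(d-1)k+s}$ to balls of radius $r$, with some $s>2$. For a unit vector $e$, the set $\{|\sigma^*e|\leq r\}$ is the $r$-neighborhood of a subspace of dimension $(d-1)k$, so its mass is at most $Nr^s$. Then $\int|\sigma^*e|^{-2}\,d\mu\leq N$ and $\int\cE_0\,d\mu<\infty$, which is a contradiction.
\end{remark}

From now until Section \ref{s.one} the matrix $\sigma$ is fixed. Define vector fields
$$
V_0=(1-\Delta_\sigma)^{-1}b,\qquad V_i=-Z_iV_0,\quad i=1,\dots,k,
$$
and set $V=(V_0,\dots,V_k)$. Then $V,ZV\in L_2(Q)$ and
\begin{equation}\label{V}
b=V_0+Z_iV_i,\qquad \cE_\eps=\int_0^T\!\!\int_{\bR^d}\min(|\xi|,1/\eps)^2|\hat V|^2\,d\xi dt .
\end{equation}
In particular, (A) says that $DV\in L_2(Q)$.

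\section{Proof of Theorem \ref{t.fp}}

Let $u$ be a bounded solution. In this section the constants $N$ may depend on $u,b,\sigma,\lambda,T$ and the dimensions.

Fix a smooth, radial, radially nonincreasing $\chi$ that equals $1$ in $B_1$ and $0$ outside $B_2$. For integers $j$ let $S_j$ be the Fourier multiplier with symbol $\chi_j(\xi)=\chi(2^{-j}\xi)$, and set
$$
P_j=S_j-S_{j-1},\qquad \tilde P_j=S_{j+2}-S_{j-2},
$$
$$
\|f\|_*^2=\|f\|^2+\|Zf\|^2,\qquad a_j=a_j(t)=\|S_ju_t\|_* .
$$
The $a_j$ increase with $j$. Since $bu\in L_2(Q)$, we can apply $S_j$ to \eqref{fp} and multiply by $S_ju$. This gives
\begin{equation}\label{energy}
\|S_ju_t\|^2+\int_0^ta_j^2\,ds=\|S_ju_0\|^2+\int_0^t\big(\|S_ju\|^2+2T_j(b,u,u)+G_j\big)\,ds,
\end{equation}
where
$$
T_j(F,f,g)=\big(S_j(Ff)-FS_jf,\,DS_jg\big),\qquad G_j=\big(b,D(S_ju)^2\big).
$$
Using \eqref{div} in case (B), and integrating by parts with the help of \eqref{V} in case (A), we have
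\begin{equation}\label{G}
G_j\leq\lambda\|S_ju\|^2\ \text{ in case (B)},\qquad G_j\leq N\|DV\|\,a_j\ \text{ in case (A)}.
\end{equation}

{\em Step 1. The flux through one scale\/}. We claim that, for $j\geq0$ and almost all $t$,
\begin{equation}\label{flux}
|T_j(b,u,u)|\leq N\|DS_jV\|\,\|\tilde P_ju\|_*+N\sum_{l\geq j-2}2^{j-l}\|DP_lV\|\,a_{l+4}.
\end{equation}
We decompose $b=S_{j-3}b+\sum_{l\geq j-2}P_lb$ in $L_2$ and treat the two parts separately.

By writing the commutator $S_j(Ff)-FS_jf$ through the kernel of $S_j$ and using $\|F(\cdot-z)-F\|\leq|z|\,\|DF\|$, we see that its $L_1$-norm is at most $N2^{-j}\|DF\|\,\|f\|$ and its $L_2$-norm is at most $N2^{-j}\|DF\|\,\|f\|_\infty$. Hence
\begin{equation}\label{comm}
|T_j(F,f,g)|\leq N\|DF\|\min\big(\|f\|\,\|g\|_\infty,\|f\|_\infty\|g\|\big).
\end{equation}
In $T_j(S_{j-3}b,f,g)$, a frequency $\xi$ of $f$ and a frequency $\xi'$ of $g$ interact only if $|\xi-\xi'|\leq2^{j-2}$ and $(\chi_j(\xi')-\chi_j(\xi))\chi_j(\xi')\neq0$. This forces $|\xi|,|\xi'|\in[2^{j-1},2^{j+2}]$, where the symbol of $\tilde P_j$ equals one. Set $f=\tilde P_ju$ and $F_i=S_{j-3}V_i$. The form $T_j$ is invariant under simultaneous translations of its three arguments, so that
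$$
T_j(S_{j-3}b,u,u)=T_j(F_0,f,f)-T_j(F_i,Z_if,f)-T_j(F_i,f,Z_if).
$$
Since $\|f\|_\infty\leq N$, estimate \eqref{comm} gives the first term in \eqref{flux}.

For $l\geq j-2$, the spectrum of $P_lb\cdot DS_j^2u$ lies in $B_{2^{l+4}}$. Therefore
$$
T_j(P_lb,u,u)=\big(P_lb,\;S_{l+4}u\,DS_j^2u-S_ju\,DS_ju\big).
$$
By \eqref{V} and the product rule,
$$
|(P_lb,fg)|\leq N\|P_lV\|\big(\|f\|_*\|g\|_\infty+\|f\|_\infty\|g\|_*\big).
$$
For both products above the expression in parentheses is at most $N2^ja_{l+4}$. As $\|P_lV\|\leq2^{1-l}\|DP_lV\|$, we obtain \eqref{flux}.

{\em Step 2. A rough bound\/}. Let $A_j=\|a_j\|_{L_2(0,T)}$. We show that
\begin{equation}\label{rough}
A_j\leq N(\alpha)2^{\alpha j},\quad j\geq0,\quad\text{for every }\alpha>0 .
\end{equation}
We have $2T_j(b,u,u)+G_j=2(S_j(bu),DS_ju)\leq N2^j\|b\|$, so \eqref{energy} gives \eqref{rough} for $\alpha=1/2$. Suppose it holds for some $\alpha\leq1/2$. By \eqref{V}, in both cases (A) and (B),
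\begin{equation}\label{oj}
\int_0^T\|DP_jV\|^2\,dt\leq\int_0^T\|DS_jV\|^2\,dt\leq4\cE_{2^{-j}}=o(j),\qquad j\to\infty .
\end{equation}
Hence \eqref{energy}, \eqref{G} and \eqref{flux} yield
$$
A_j^2\leq N+N\sum_{l\geq j-2}2^{j-l}(l+3)^{1/2}A_{l+4}\leq N(j+1)^{1/2}2^{\alpha j}.
$$
Thus \eqref{rough} holds with $2\alpha/3$ in place of $\alpha$, and we iterate.

{\em Step 3. Averaging over scales\/}. For $\theta\in[3/4,1)$ write $\langle c_j\rangle=(1-\theta)\sum_{j\geq0}\theta^jc_j$ and set
$$
e=\langle\|S_ju\|^2\rangle,\qquad a^2=\langle a_j^2\rangle,\qquad \gamma^2=\langle\|DS_jV\|^2\rangle .
$$
By \eqref{rough}, $a\in L_2(0,T)$. The constants below do not depend on $\theta$. For $f\in L_2$,
\begin{equation}\label{square}
\sum_{j\geq0}\theta^j\|\tilde P_jf\|^2+\sum_{j\geq-2}\theta^j\|P_jf\|^2\leq N\langle\|S_jf\|^2\rangle .
\end{equation}
Indeed, given $\xi$, let $n$ be the least nonnegative integer with $|\xi|\leq2^n$. Then $\langle\chi_j^2(\xi)\rangle\geq\theta^n$, whereas the symbols on the left lie in $[0,1]$ and vanish at $\xi$ unless $|j-n|\leq3$.

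Also, $\sum_{0\leq j\leq l+2}\theta^j2^{j-l}\leq N\theta^l$, because $2\theta\geq3/2$. Therefore \eqref{flux} gives
$$
\langle|T_j(b,u,u)|\rangle\leq N(1-\theta)\Big(\sum_{j\geq0}\theta^j\|DS_jV\|\,\|\tilde P_ju\|_*+\sum_{l\geq-2}\theta^l\|DP_lV\|\,a_{l+4}\Big).
$$
Apply the Cauchy--Schwarz inequality to both sums. Since \eqref{square} is an inequality between symbols, we may use it for the factors $\|\tilde P_ju\|_*$ and $\|DP_lV\|$. We find
$$
2\langle|T_j(b,u,u)|\rangle\leq N(1-\theta)^{1/2}\gamma a\leq a^2/2+N(1-\theta)\gamma^2 .
$$
Averaging \eqref{energy} now leads to
\begin{equation}\label{avg}
e(t)+\frac12\int_0^ta^2\,ds\leq\|u_0\|^2+N(1-\theta)\int_0^T\gamma^2\,ds+\int_0^t\big(e+\langle G_j^+\rangle\big)\,ds .
\end{equation}
Let $\theta\uparrow1$. By \eqref{oj}, the middle term on the right is at most $N(1-\theta)^2\sum_j\theta^jo(j)$, which tends to zero. Furthermore, $e(t)\to\|u_t\|^2$ and $a(t)\to\|u_t\|_*\in[0,\infty]$.

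In case (B) we get
$$
\|u_t\|^2+\frac12\int_0^t\|u\|_*^2\,ds\leq\|u_0\|^2+\int_0^t(1+\lambda)\|u\|^2\,ds .
$$
By linearity and Gronwall's inequality, this proves the theorem in case (B). In case (A) we have $\langle G_j^+\rangle\leq a^2/4+N\|DV\|^2$, and \eqref{avg} shows that $Zu\in L_2(Q)$.

{\em Step 4. Uniqueness in case\/} (A). We prove a little more, for use in Section \ref{s.crit}. For $\eta\in(0,1)$ set $\phi_\eta(v)=(v^2+\eta^2)^{1/2}-\eta$.

\begin{lemma}\label{l.stab}
Let {\rm(A)} hold and let $u$ be a bounded solution. There are nonnegative $h_{\eta,\delta}\in L_1(0,T)$ with
$$
\limsup_{\delta\downarrow0}\int_0^Th_{\eta,\delta}\,dt\leq N\eta^{1/2}
$$
and the following property. If $q$ solves \eqref{fp} on $[s,t]$ with $b^{(\delta)}$ in place of $b$, stays in a bounded subset of the Schwartz space, and satisfies $\|q\|_1\leq1$, then
$$
\int\phi_\eta(u_t^{(\delta)}-q_t)\,dx\leq\int\phi_\eta(u_s^{(\delta)}-q_s)\,dx+\int_s^th_{\eta,\delta}\,dr .
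$$
\end{lemma}

Proof. We use a form of the DiPerna--Lions commutator. Let $R_\delta(F,g)=\dv\big(F^{(\delta)}g^{(\delta)}-(Fg)^{(\delta)}\big)$, that is,
$$
R_\delta(F,g)(x)=g^{(\delta)}\dv F^{(\delta)}(x)+\int\big[F^{(\delta)}(x)-F(x-z)\big]\cdot D\zeta_\delta(z)\,g(x-z)\,dz .
$$
Then
$$
\|R_\delta\|_1\leq N\|DF\|\,\|g\|,\quad \|R_\delta\|\leq N\|DF\|\,\|g\|_\infty,\quad \|R_\delta\|\leq N\|DF\|_\infty\|g\| .
$$
For $F,g\in C_0^\infty$, clearly $R_\delta\to0$ in $L_2$. By the third bound the same is true for $F\in C_0^\infty$ and $g\in L_2$, and the convergence also holds in $L_1$, since the supports stay bounded. By the first two bounds, for $F\in H^1$ we have $R_\delta\to0$ in $L_1$ if $g\in L_2$, and in $L_2$ if $g\in L_2\cap L_\infty$.

We already know that $Zu\in L_2(Q)$. By \eqref{V} and the product rule, $R_\delta(b,u)=r_0+Z_ir_i$, where
$$
r_0=R_\delta(V_0,u)-R_\delta(V_i,Z_iu),\qquad r_i=R_\delta(V_i,u),\quad i\geq1.
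$$
By dominated convergence in $t$, we have $r_0\to0$ in $L_1(Q)$ and $r_i\to0$ in $L_2(Q)$, $i\geq1$.

The function $v=u^{(\delta)}-q$ is smooth in $x$, all its $x$-derivatives are in $L_1\cap L_\infty$, and
$$
\partial_tv=(1/2)\Delta_\sigma v-\dv(b^{(\delta)}v)+r_0+Z_ir_i .
$$
Write $\phi=\phi_\eta$, $\psi(v)=v\phi'(v)-\phi(v)$ and $c_i=\dv V_i^{(\delta)}$. Then $\dv b^{(\delta)}=c_0+Z_ic_i$ and $\psi'=v\phi''$. Integrating by parts we find
$$
\frac d{dt}\int\phi(v)\,dx=\int\Big(\phi'r_0-\psi c_0+\phi''\big[(vc_i-r_i)Z_iv-\tfrac12|Zv|^2\big]\Big)dx .
$$
The square bracket is at most $\sum_{i\geq1}(v^2c_i^2+r_i^2)$. Moreover,
$$
|\phi'|\leq1,\quad 0\leq\phi''\leq1/\eta,\quad v^2\phi''\leq\eta,\quad 0\leq\psi\leq\min(\eta,|v|),
$$
so that $\|\psi(v)\|^2\leq\eta\|v\|_1\leq N\eta$. Hence we can take
$$
h_{\eta,\delta}=\|r_0\|_1+N\eta^{1/2}\|DV\|+N\eta\|DV\|^2+\eta^{-1}\sum_{i\geq1}\|r_i\|^2 .
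$$
The lemma is proved. \qed

If $u_0=0$, we take $q=0$ and let $\delta\downarrow0$ and then $\eta\downarrow0$. This gives $\|u_t\|_1=0$ and finishes the proof of Theorem \ref{t.fp}. \qed

\section{Dependence of solutions on the initial data}

We begin with some standard facts about \eqref{sded}. For every $n\geq0$ we have $\|D^nb^{(\delta)}(t)\|_\infty\leq N(n,\delta)\|b(t)\|$, which is integrable in $t$. Since the noise is additive, $x_0\mapsto x_t^\delta$ is a diffeomorphism, and all derivatives of it and of its inverse are bounded by nonrandom constants. It moves points by at most $N(\delta)+|\sigma w_t|$, and its Jacobian is $\exp\int_0^t\dv b^{(\delta)}(s,x^\delta_s)\,ds$. Hence an initial density of Schwartz class produces densities that stay bounded in the Schwartz space and solve \eqref{fp} with drift $b^{(\delta)}$. On $[s,t]$ their supremum grows at most by the factor
\begin{equation}\label{jac}
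\exp\int_s^t\|(\dv b^{(\delta)})^-\|_\infty\,dr .
\end{equation}
The same remarks apply in $\bR^{2d}$ to a pair of such equations driven by one $w$.

In case (A) the factor \eqref{jac} need not be bounded in $\delta$, and we will have to discard a small part of the mass. By a \emph{weight} for a solution $y_t$ of \eqref{sded} we mean a process
$$
\pi_t=\prod_{n:\,t_n\leq t}\kappa_n(y_{t_n}),
$$
where the $t_n\in(0,T)$ are finitely many nonrandom times and the $\kappa_n$ are nonrandom smooth $[0,1]$-valued functions with bounded derivatives. The \emph{weighted density} $q_t$ is the density of the measure $\Gamma\mapsto E\pi_tI_\Gamma(y_t)$. By the Markov property it evolves as described above between the $t_n$, and $q_{t_n}=\kappa_nq_{t_n-}$. For Theorem \ref{t.two} only $\pi\equiv1$ is needed.

\begin{lemma}\label{l.two}
Set $\cE=\cE_0$ in case {\rm(A)} and $\cE=\cE_\eps$ in case {\rm(B)}. Let $0<\delta',\delta''\leq\eps$, and let $\nu\in C_0^\infty(\bR^d)$ be a probability density with $\nu\leq K$. Let $y_t'$ and $y_t''$ solve \eqref{sded} with $\delta'$ and $\delta''$, respectively, and with the same $w$, and let $(y_0',y_0'')$ have density $\nu(x)\zeta_\eps(x-y)$. Suppose that $\pi',\pi''$ are weights for $y',y''$ whose weighted densities are at most $K$. Then for $t\leq T$
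\begin{equation}\label{log}
E\,\pi_t'\pi_t''\,e^{-|y_t'|}\ln\Big(1+\frac{|y_t'-y_t''|^2}{\eps^2}\Big)\leq N(1+\cE),
\end{equation}
where $N$ depends only on $d,k,\zeta,K,T$ and, in case {\rm(B)}, on $\int_0^T\lambda\,dt$.
\end{lemma}

Proof. {\em Step 1. The entropy\/}. On $\bR^{2d}=\{(x,y)\}$ let $\bar Z_i$ be the sum of the operators $Z_i$ acting in $x$ and in $y$, and set
$$
\bar V_i=\big(V_i^{(\delta')}(t,x),V_i^{(\delta'')}(t,y)\big),\qquad \bar b=\bar V_0+\bar Z_i\bar V_i .
$$
Then $\bar b$ is the drift of the pair. Let $p_t$ be the density of $\Gamma\mapsto E\pi'_t\pi''_tI_\Gamma(y'_t,y''_t)$. It is of Schwartz class, its integral is at most one, and both its marginals are at most $K$. At the jump times of the weights it does not increase, and between them
$$
\partial_tp=(1/2)\bar Z_i\bar Z_ip-\dv(\bar bp).
$$
Introduce
$$
\ell=\ln\big(1+|x-y|^2/\eps^2\big),\quad m=\eps^{-d}e^{-(d+1)\ell},\quad r=p/m,\quad f(r)=r\ln(1+r),
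$$
$$
F(t)=\int_{\bR^{2d}}mf(r)\,dxdy .
$$
The function $r$ is also of Schwartz class, which justifies the integrations by parts below. At $t=0$ we have $r\leq NK$, so that $F(0)\leq N$. Young's inequality $r\ell\leq f(r)+e^\ell$ and the equality $\int me^\ell\,dy=N(d)$ show that the left-hand side of \eqref{log} is at most $F(t)+N$. Since $f$ is increasing, $F$ does not increase at the jump times. It remains to estimate $F'$ between them.

{\em Step 2. Integrating by parts along the noise\/}. The operators $\bar Z_i$ annihilate functions of $x-y$, in particular $m$ and $D\ln m$. With $g(r)=rf'(r)-f(r)=r^2/(1+r)$ we therefore have
$$
F'=\int f'(r)\,\partial_tp=-\frac12\int mf''(r)|\bar Zr|^2-\int g(r)\dv(m\bar b).
$$
For $i=0,\dots,k$ set
$$
h_i=\bar V_i\cdot D\ln m+\dv\bar V_i\ \text{ in case (A)},\qquad h_i=\bar V_i\cdot D\ln m\ \text{ in case (B)} .
$$
With the convention that $\lambda=0$ in case (A), in both cases
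$$
\dv(m\bar b)\geq m\,(h_0+\bar Z_ih_i-2\lambda).
$$
Now use that $0\leq g(r)\leq r$ and $g'(r)=rf''(r)=1-(1+r)^{-2}\in[0,1]$. We get
\begin{align*}
F'&\leq\int p\,(|h_0|+2\lambda)+\int mf''(r)\Big(rh_i\bar Z_ir-\frac12|\bar Zr|^2\Big)\\
&\leq\int p\,(|h_0|+2\lambda)+\frac12\sum_{i\geq1}\int mr^2f''(r)h_i^2
\leq1+2\lambda+\sum_{i\geq0}\int p\,h_i^2 .
\end{align*}

{\em Step 3. Estimating $h_i$\/}. We have
$$
|\bar V_i\cdot D\ln m|\leq N\frac{|V^{(\delta')}(x)-V^{(\delta'')}(y)|}{\eps+|x-y|}.
$$
Recall that, for smooth $v$,
$$
|v(x)-v(y)|\leq N|x-y|\big(M|Dv|(x)+M|Dv|(y)\big),
$$
where $M$ is the Hardy--Littlewood maximal operator (see, for instance, \cite{CDL}). We apply this to $V^{(\eps)}$ and obtain $|h_i|\leq NH(t,x)+NH(t,y)$ with
$$
H=M|DV^{(\eps)}|+\eps^{-1}|V^{(\delta')}-V^{(\eps)}|+\eps^{-1}|V^{(\delta'')}-V^{(\eps)}|
$$
in case (B). In case (A) one adds $|DV^{(\delta')}|+|DV^{(\delta'')}|$ to $H$.

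For $\delta\leq\eps$ the symbols of the operators $v\mapsto Dv^{(\eps)}$ and $v\mapsto\eps^{-1}(v^{(\delta)}-v^{(\eps)})$ are bounded by $N\min(|\xi|,1/\eps)$. By \eqref{V} and the maximal theorem, $\|H\|^2_{L_2(Q)}\leq N\cE$. Since the marginals of $p$ are at most $K$, we conclude that $\int_0^T\!\int ph_i^2\leq N\cE$. The lemma is proved. \qed

\begin{remark}
Let $k\geq3$ in Theorem \ref{t.two}. For almost every $\sigma$ we have $\cE_\eps\leq\cE_0<\infty$. By (U) and Fatou's lemma, \eqref{log} with $\pi'=\pi''=1$ then holds for the solutions of \eqref{sde} itself, with a bound independent of $\eps$. This logarithmic estimate of difference quotients is our counterpart of the derivative estimate of \cite{Kr}.
\end{remark}

\section{Proof of Theorem \ref{t.crit}}\label{s.crit}

{\em Step 1. Uniqueness in law\/}. Let $x_t$ be a regular solution, let $0=s_0<\dots<s_n<T$, and let $f_0,\dots,f_n$ be bounded Borel functions. By It\^o's formula, the densities of
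$$
\Gamma\mapsto E\,f_0(x_{s_0})\cdots f_n(x_{s_n})I_\Gamma(x_t),\qquad t\in[s_n,T],
$$
form a bounded solution of \eqref{fp} on $[s_n,T]$. Theorem \ref{t.fp} applies on this interval, so that they are determined by the distribution of $(x_{s_0},\dots,x_{s_n})$. Induction on $n$ proves part (a) of (U).

In Steps 2--4 we fix a probability density $\rho_0$. In case (B) it is any bounded density, and we choose $K$ so that $\rho_0\leq K/2$. In case (A) it is the initial density of a regular solution. We then denote by $\rho_t$ the densities of this solution and choose $K$ so that $\rho_t\leq K/2$ for all $t$. By $\nu$ we denote probability densities of class $C_0^\infty$ with $\nu\leq K$. Such $\nu$ approximate $\rho_0$ in $L_1$.

{\em Step 2. Constructing the weights\/}. We claim that there are a constant $K_1\geq K$ and a function $\omega(\delta)$, tending to zero as $\delta\downarrow0$, with the following property. For all $\nu$ and $\delta$, the solution of \eqref{sded} with initial density $\nu$ has a weight such that
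\begin{equation}\label{weight}
q_t\leq K_1,\qquad E(1-\pi_T)\leq\|\nu-\rho_0\|_1+\omega(\delta).
\end{equation}
In case (B), owing to \eqref{jac}, we take $\pi\equiv1$ and $K_1=K\exp\int_0^T\lambda\,dt$.

In case (A) choose the $t_n$ so that \eqref{jac} is at most $2$ on each interval of the resulting partition of $[0,T]$. Take a smooth $\kappa:[0,\infty)\to[0,1]$ with bounded derivatives such that $\kappa(r)=1$ for $r\leq1$ and $1\leq r\kappa(r)\leq2$ for $r\geq1$. Define successively $\kappa_n=\kappa(q_{t_n-}/K)$. Then $q_{t_n}\leq2K$, and $q_t\leq K_1:=4K$ for all $t$.

At time $t_n$ the function $q$ changes only where $q_{t_n-}>K$, and its new value there lies in $[K,q_{t_n-}]$. As $\rho^{(\delta)}\leq K$, the quantity $|\rho^{(\delta)}-q|$ does not increase at $t_n$. Applying Lemma \ref{l.stab} with $u=\rho$ on each interval, we get
$$
\int\phi_\eta(\rho_T^{(\delta)}-q_T)\,dx\leq\|\rho_0^{(\delta)}-\nu\|_1+\int_0^Th_{\eta,\delta}\,dt .
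$$
The function $v=\rho_T^{(\delta)}-q_T$ has integral $E(1-\pi_T)$, and it satisfies $v\leq\phi_\eta(v)+\min(\eta,\rho_T^{(\delta)})$. So \eqref{weight} holds with
$$
\omega(\delta)=\|\rho_0^{(\delta)}-\rho_0\|_1+\inf_{\eta}\Big(\int_0^Th_{\eta,\delta}\,dt+\int\min(\eta,\rho_T^{(\delta)})\,dx\Big).
$$
For every $\eta$ we have $\limsup_{\delta\downarrow0}\omega(\delta)\leq N\eta^{1/2}+\int\min(\eta,\rho_T)\,dx$. Hence $\omega(\delta)\to0$.

{\em Step 3. Convergence at a fixed time\/}. Fix $\nu$, $t$, and $r,R>0$. Take $y',y''$ as in Lemma \ref{l.two}, with $\delta'\leq\delta''=\eps$. Their initial densities are $\nu$ and $\nu^{(\eps)}$, and Step 2 supplies weights $\pi',\pi''$. Since $\pi'_t$ does not increase in $t$,
$$
E\pi_t'|y_t'|\leq E|y_0'|+E|\sigma w_t|+(TK_1)^{1/2}\|b\|_{L_2(Q)}\leq N(\nu).
$$
Using $1-\pi'\pi''\leq(1-\pi')+(1-\pi'')$, Chebyshev's inequality, and Lemma \ref{l.two} with $K_1$ in place of $K$, we obtain
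$$
P(|y_t'-y_t''|>r)\leq E(1-\pi_T')+E(1-\pi_T'')+\frac{N(\nu)}R+\frac{Ne^R(1+\cE)}{\ln(1+r^2/\eps^2)} .
$$
In both cases (A) and (B) the last term tends to zero as $\eps\downarrow0$. Letting first $\eps\downarrow0$ and then $R\to\infty$ gives
$$
\limsup_{\eps\downarrow0}\ \sup_{\delta'\leq\eps}P(|y_t'-y_t''|>r)\leq2\|\nu-\rho_0\|_1 .
$$
Now let $x_0$ have density $\rho_0$. The probability $P(|x_t^{\delta_1}-x_t^{\delta_2}|>2r)$ changes by at most $\|\nu-\rho_0\|_1$ if $\rho_0$ is replaced by $\nu$. After this replacement we compare both processes with the same $y''$, and find
$$
\limsup_{\delta_1,\delta_2\downarrow0}P(|x_t^{\delta_1}-x_t^{\delta_2}|>2r)\leq5\|\nu-\rho_0\|_1 .
$$
Since $\nu$ is arbitrary, $x_t^\delta$ converges in probability for each $t$.

{\em Step 4. Passing to the limit in the equation\/}. We use \eqref{weight} and Chebyshev's inequality, and let $\nu\to\rho_0$. For Borel $g\geq0$ and Borel $\Gamma$ this gives
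\begin{equation}\label{kr}
P\Big(\int_0^Tg(t,x_t^\delta)\,dt>r\Big)\leq\omega(\delta)+r^{-1}(TK_1)^{1/2}\|g\|_{L_2(Q)},
\end{equation}
\begin{equation}\label{dens}
P(x_t^\delta\in\Gamma)\leq\omega(\delta)+K_1|\Gamma| .
\end{equation}
Take a continuous compactly supported $\beta$ close to $b$ in $L_2(Q)$. By Step 3, $\int_0^T|\beta(t,x_t^{\delta_1})-\beta(t,x_t^{\delta_2})|\,dt\to0$ in probability. Combining this with \eqref{kr} for $g=|b^{(\delta)}-\beta|$, we see that
\begin{equation}\label{cauchy}
\int_0^T\big|b^{(\delta_1)}(t,x_t^{\delta_1})-b^{(\delta_2)}(t,x_t^{\delta_2})\big|\,dt\to0
\end{equation}
in probability as $\delta_1,\delta_2\downarrow0$. Hence $x_t^\delta$ converges, uniformly in $t$ in probability, to a continuous process $\bar x_t$ adapted to the completed filtration of $x_0$ and $w$.

By \eqref{dens}, $P(\bar x_t\in\Gamma)\leq K_1|\Gamma|$ for open, and then for all Borel, $\Gamma$. Therefore \eqref{kr} holds for $\bar x$ with $\omega=0$. The same argument then proves \eqref{cauchy} with $b(t,\bar x_t)$ in place of $b^{(\delta_2)}(t,x_t^{\delta_2})$. Thus $\bar x$ is a regular strong solution. In case (B) this is the asserted existence.

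{\em Step 5. Every regular solution is the limit\/}. We argue in the spirit of \cite{Ch}. Let $x$ be a regular solution, and construct $\bar x$ from its $x_0$ and $w$. By Step 1, $x$ and $\bar x$ have the same distribution. The path $x^\delta$ is a Borel function of $(x_0,\sigma w)$, and equation \eqref{sde} expresses $(x_0,\sigma w)$ as a Borel function of the solution. So there is a Borel mapping $\Phi_\delta$ such that $x^\delta=\Phi_\delta(x)=\Phi_\delta(\bar x)$ almost surely. It follows that $\sup_t|x_t-x_t^\delta|$ and $\sup_t|\bar x_t-x_t^\delta|$ have the same distribution. This proves part (b) of (U) and the theorem. \qed

\section{Proof of Theorem \ref{t.one}}\label{s.one}

We use random alternating shears whose scales shrink as $t\downarrow0$, a device used for pathwise nonuniqueness by Hess-Childs and Rowan \cite{HR}. Each of our shears contains so many wave vectors that one of them is almost orthogonal to $\sigma$. In this section $i=\sqrt{-1}$.

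{\em Step 1. The drift\/}. Let $t_n=1/n$ and $J_n=(t_{n+1},t_n]$. Set $c(n)=1$ for even $n$ and $c(n)=2$ for odd $n$. Let $\gamma_{nj}$ be complex random variables whose real and imaginary parts are all independent standard normal. Define
$$
g_n(r)=\sum_{|j|\leq n2^n}\gamma_{nj}e^{ijr},
$$
$$
\psi(t,x)=(-1)^nn^54^{-n}\,{\rm Im}\big[e^{i2^nx^{c(n+1)}}g_n(x^3)\big],\qquad t\in J_n .
$$
Take $\chi\in C_0^\infty(\bR^d)$ equal to $1$ in $B_1$ and set
$$
\beta=(D_2\psi,-D_1\psi,0,\dots,0),\qquad b=(D_2(\chi\psi),-D_1(\chi\psi),0,\dots,0).
$$
The field $b$ is divergence free, has compact support, and coincides with $\beta$ in $B_1$. On $J_n$ the only nonzero component of $\beta$ is
$$
\beta^{c(n)}=n^52^{-n}\,{\rm Re}\big[e^{i2^nx^{c(n+1)}}g_n(x^3)\big].
$$

For $p\geq2$ we have $E\|g_n\|^p_{L_p(0,2\pi)}\leq N(p)(n2^n)^{p/2}$. By the inequalities of Nikol'skii and Bernstein,
$$
\sup|g_n|\leq N(n2^n)^{1/p}\|g_n\|_{L_p(0,2\pi)},\qquad \sup|g_n'|\leq n2^n\sup|g_n| .
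$$
By the Borel--Cantelli lemma, almost surely $\sup|g_n|=O(2^{sn})$ for all $s>1/2$. Hence, almost surely, for every $\alpha\in(0,1/2)$ there is $N$ such that
\begin{equation}\label{holder}
|b|+|\beta|\leq N2^{-\alpha n},\qquad|Db|\leq N2^{(1-\alpha)n}\quad\text{on }J_n .
\end{equation}
This gives the required bounds in $C^\alpha$.

{\em Step 2. Separation of trajectories\/}. Fix $\sigma=(\sigma^1,\dots,\sigma^d)$ with $\sigma^3\neq0$. Let $x_0$ be uniformly distributed in $B_{1/2}$, and let $x_0$, $w$ and $\gamma=(\gamma_{nj})$ be independent. Let $y^n$ solve \eqref{sde} with drift $\beta I_{t>t_{n+1}}$. Fix $n\geq2$, put $z=y^n-y^{n-1}$, and for $m\leq n$ set
$$
z_m=z^{c(m)}(t_m),\qquad \Omega_m=\{|e^{i2^{m-1}z_m}-1|\geq m^{-2}\}.
$$
Let $\Omega_{n+1}$ be the whole space. Let $\cG_m$ be generated by $x_0$, $w$ and the $\gamma_{lj}$ with $l>m$.

On $J_m$ the coordinates with numbers $c(m+1)$ and $3$ move only by the noise, and $z^3\equiv0$. Therefore
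$$
z_m=z^{c(m)}(t_{m+1})+m^52^{-m}\,{\rm Re}\sum_{|j|\leq m2^m}\gamma_{mj}\Theta_{mj},
$$
where the first term and the $\Theta_{mj}$ are $\cG_m$-measurable and, for $m<n$,
\begin{equation}\label{theta}
|\Theta_{mj}|=|e^{i2^mz_{m+1}}-1|\;\Big|\int_{J_m}\exp\big(i(2^m\sigma^{c(m+1)}+j\sigma^3)w_t\big)\,dt\Big| .
\end{equation}
For $m=n$ only $y^n$ has a drift on $J_m$, and \eqref{theta} holds with the first factor replaced by $1$.

Let $\mu$ be the least integer $\geq32$ such that, for all $m\geq\mu$,
$$
m|\sigma^3|\geq|\sigma^1|+|\sigma^2|,\qquad|\sigma^3|\operatorname{osc}_{J_m}w\leq1 .
$$
It is finite, and depends only on $\sigma$ and $w$. If $m\geq\mu$, there is $j$ with $|j|\leq m2^m$ and $|2^m\sigma^{c(m+1)}+j\sigma^3|\leq|\sigma^3|$. For this $j$ the phase in \eqref{theta} varies by at most $1$, so the modulus of the integral is at least $|J_m|/2\geq1/(4m^2)$. On $\Omega_{m+1}$ the first factor in \eqref{theta} is also at least $1/(4m^2)$.

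Thus, on $\Omega_{m+1}\cap\{\mu\leq m\}\in\cG_m$, the variable $2^{m-1}z_m$ is conditionally normal given $\cG_m$, with standard deviation at least $m/32\geq1$. The density of such a variable modulo $2\pi$ is bounded by an absolute constant. Hence
$$
P\big(\Omega_m^c\cap\Omega_{m+1}\cap\{\mu\leq m\}\big)\leq Nm^{-2}.
$$
On $\Omega_m$ we have $|z_m|\geq r_m:=2^{-m}m^{-2}$. Summing, for all $n\geq m$ we get
\begin{equation}\label{sep}
P\big(|y^n_{t_m}-y^{n-1}_{t_m}|<r_m\big)\leq P(\mu>m)+N/m .
\end{equation}

{\em Step 3. Fixing the drift\/}. Let $p_{nm}(\gamma,\sigma)$ be the probability in \eqref{sep} computed with $\gamma$ frozen. It is jointly measurable. By \eqref{sep} and Fatou's lemma, for each $\sigma$ with $\sigma^3\neq0$ and almost all $\gamma$,
\begin{equation}\label{good}
\liminf_{m\to\infty}\,\liminf_{n\to\infty}p_{nm}(\gamma,\sigma)=0 .
\end{equation}
By Fubini's theorem we can fix $\gamma$ for which \eqref{holder} holds and \eqref{good} holds for almost every $\sigma$. For such a $\sigma$ choose $m$ so that
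$$
\liminf_{n\to\infty}p_{nm}<\frac14,\quad\int_0^{t_m}\|\beta\|_\infty\,dt<\frac14,\quad P\Big(\sup_{t\leq t_m}|\sigma w_t|\geq\frac14\Big)<\frac14 .
$$
Let $x^n$ solve \eqref{sde} with drift $bI_{t>t_{n+1}}$. Outside the last event, all the $y^n$ stay in $B_1$ and coincide with $x^n$ up to time $t_m$. Consequently, for infinitely many $n$,
$$
P\big(|x^n_{t_m}-x^{n-1}_{t_m}|\geq r_m\big)\geq1/2 .
$$

The distributions of $(x^n,x^{n-1},w)$ are tight. Let $(x,x',w)$ be a weak limit along a subsequence of these $n$. Then $w$ is a Wiener process relative to the filtration generated by the triple, and $x_0=x'_0$. Since $b$ is continuous in $x$ and $\|b(t)\|_\infty$ is integrable, both $x$ and $x'$ satisfy \eqref{sde}. The flows defining $x^n$ preserve Lebesgue measure, so the densities of $x^n_t$, and hence those of $x_t$ and $x'_t$, are at most $1/|B_{1/2}|$. Finally, $P(|x_{t_m}-x'_{t_m}|\geq r_m)\geq1/2$. The theorem is proved. \qed

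\begin{remark}\label{r.exc}
The separation in Step 2 involves only the first three coordinates of the noise. Let $\sigma$ be any matrix of rank between $1$ and $d-2$. After a linear change of variables in $\bR^d$, the first three coordinates of $\sigma w_t$ become a scalar Wiener process times any prescribed nonzero vector, which we can choose to satisfy \eqref{good}. Hence every such $\sigma$ is exceptional in Theorem \ref{t.two} for some bounded divergence free $b$.
\end{remark}

\begin{remark}\label{r.q}
Take instead $t_n=\sum_{l\geq n}l^{-2}4^{-l}$ and $g_n=\gamma_{n0}$, and drop the factor $4^{-n}$ in $\psi$. Then $b\in L_q((0,t_1),L_\infty)$ for all $q<2$. For any $k$ and $\sigma$, almost surely, the oscillation of $2^m\sigma w_t$ on $J_m$ is at most $1$ for all large $m$. The standard deviation in Step 2 is then at least $m/16$, and the proof goes through. So the exponent $2$ in Theorem \ref{t.two} cannot be lowered by adding more Wiener processes. For nondegenerate noise, examples of this kind are due to \cite{HR}.
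\end{remark}

\end{document}
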